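\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{hyp}[theo]{Assumption}
\newtheorem{nb}[theo]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Q{\mathcal Q}
\def\cL{\mathcal L}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\sE{\mathsf E}
\def\sD{\mathsf D}
\def\ep{\varepsilon}
\def\dd{\,\mathrm d}
\def\dv{\operatorname{div}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\ttl}[1]{\textit{\textbf{#1}}}

\title[Granular gases in a particle bath: the limit through shocks]
{Hydrodynamic limit through shocks for the inelastic Boltzmann equation driven by a particle bath}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider inelastic hard spheres which move in $\R^3$ under a constant force and collide with a Maxwellian host medium. We construct global solutions with large variations of density, bounded uniformly in time and in the Knudsen number. We prove that they converge, for all times, to the Kruzhkov entropy solution of a scalar conservation law, with shocks of any amplitude and geometry. Without force, a nonlinear diffusion equation is obtained. The force, and the product of density and inelasticity, are small but stay fixed in the limit. The proof shadows the kinetic density by the solution of a parabolic equation with a feedback control.
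\end{abstract}

\section{Introduction}

A powder suspended in a gas can be described as a system of inelastic hard spheres which collide with each other and with the particles of a host medium of prescribed distribution. If the grains also feel a constant force $G\in\R^3$, such as gravity, their distribution $f(t,x,v)$, $x,v\in\R^3$, obeys
\begin{equation}\label{be}
\partial_tf+v\cdot\nabla_xf+G\cdot\nabla_vf=\tau\Q(f,f)+\cL f .
\end{equation}
Here $\Q$ is the Boltzmann operator with restitution coefficient $e\in(0,1]$ and $\cL$ is the linear scattering operator of the \ttl{particle bath}. The parameter $\tau\ge0$ measures the density of the grains.

For $G=0$, Bisi, Carrillo and Lods \cite{BCL} proved that \eqref{be} has space homogeneous steady states of any mass. Uniqueness and stability of these states were obtained for $e$ close to $1$ in \cite{BCaL,CL}. Sanabria \cite{Sa} then treated small inhomogeneous perturbations of one such state on the torus. For an elastic gas on the torus with weak self-collisions, see \cite{FG,EP}.

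These steady states $F_\rho$ play the role of local equilibria. The model was studied in \cite{BS}, and more recently in \cite{GG}, in order to obtain \emph{macroscopic equations} for the powder; those derivations are formal. Since only mass is conserved, one expects that $f\approx F_{\rho(t,x)}$ on scales much larger than the mean free path, where
\begin{equation}\label{scl}
\partial_t\rho+\dv_x j(\rho)=0,\qquad j(\rho)=\int_{\R^3}vF_\rho(v)\dd v .
\end{equation}
This is Kynch's equation of sedimentation \cite{Ky}. Collisions between grains make $j$ nonlinear (Remark \ref{nonlin}), so that shocks appear.

Limits which remain valid after shocks are known in two situations. For BGK models of scalar laws, relaxation systems and the Pauli equation \cite{PT,Na,BCS}, they follow from a comparison principle, which provides an $L^\infty$ bound and all the Kruzhkov entropies. For the elastic Boltzmann equation, the results that we know concern small waves in one space dimension; see \cite{Yu,HWWY} and the recent works \cite{CKK,GD}. For granular gases, the incompressible limit of \cite{ALT} deals with small smooth fluctuations and lets $e\to1$ with the Knudsen number. Equation \eqref{be} has no comparison principle, no known entropy adapted to the states $F_\rho$, and no explicit equilibria. Moreover, its Chapman--Enskog expansion contains dispersive terms, and such terms can select shocks that violate the entropy condition \cite{JMS}.

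In this paper we justify \eqref{scl} \ttl{in three space dimensions, for all times and for arbitrary bounded densities}. We normalize the initial density to lie in $[0,1]$, let $\tau$ range in any given bounded interval, and assume that $|G|+\tau(e^{-2}-1)$ is below a fixed threshold. This covers weakly inelastic grains at any density, and any restitution coefficient if the grains are dilute. We prove that
\begin{itemize}
\item data which vary slowly on the scale of the mean free path generate global, uniformly bounded solutions (Theorem \ref{global});
\item as the Knudsen number $\ep$ tends to $0$, with $e,\tau,G$ fixed, these solutions converge strongly to $F_\rho$, where $\rho$ is the entropy solution of \eqref{scl}, at the rate $\ep^{1/4}$ for $BV$ data (Theorem \ref{main});
\item if $G=0$, they converge on the parabolic time scale to the solution of a nonlinear diffusion equation (Theorem \ref{diff}).
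\end{itemize}
No convexity of $j$ and no structure of the shock set are needed. Strong forces, non-Maxwellian hosts, and gases which are both dense and strongly inelastic are not covered.

The idea is to look for entropy inequalities not for $f$, but for a \emph{shadow} $w$ of its density. This function solves a viscous conservation law with an additional flux $\Phi$, bounded by a fraction of $|\nabla w|$. Whatever $\Phi$ is, $w$ satisfies the maximum principle and all entropy inequalities. We write the difference between the density and $w$ as $\dv Z$, and choose $\Phi$ as a feedback which damps $Z$ at a rate proportional to $|\nabla w|$. It turns out that $Z$ stays small for all times. The main obstacle is that the dispersive terms act on $Z$ also where $w$ is flat and there is no damping. We control them by the dissipation of Fisher information along the adjoint equation.

Section 2 presents the model and the classical tools. Section 3 studies the collision operators and the steady states. Section 4 contains the kinetic estimates and derives an equation for the density. The shadow is constructed in Section 5. The main results are stated and proved in Sections 6 and 7.

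\section{Preliminaries}

We write $\la v\ra=\sqrt{1+|v|^2}$. The symbols $\nabla$, $\dv$, $\partial^\alpha$ refer to $x$, and repeated indices are summed. We fix a smooth even probability density $\varphi$ supported in the unit ball of $\R^3$ and set $\varphi_r=r^{-3}\varphi(\cdot/r)$.

\subsection{The kinetic model}
We use the operators of \cite{BCL}. Let $q=v-v_*$ and $\mathrm n\in\mathbb S^2$. Two grains leave a collision with velocities
\[
v'=v-\tfrac{1+e}2(q\cdot \mathrm n)\mathrm n,\qquad v_*'=v_*+\tfrac{1+e}2(q\cdot \mathrm n)\mathrm n .
\]
The symmetric bilinear operator $Q=\tau\Q$ is defined by
\begin{equation}\label{weak}
\int Q(f,g)\psi\dd v=\frac{\tau}{4\pi}\iiint|q\cdot \mathrm n|\,f(v)g(v_*)\,(\psi'+\psi_*'-\psi-\psi_*)\dd \mathrm n\dd v_*\dd v .
\end{equation}
It conserves mass and momentum. The host particles have mass $m_1$ and a centred Maxwellian distribution $\mathcal M_1$. They collide with the grains with restitution coefficient $e_1\in(0,1]$ and mean free path $\lambda$. With $\kappa=\frac{m_1(1+e_1)}{2(1+m_1)}\in(0,1)$,
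\[
\int\psi\,\cL f\dd v=\frac1{2\pi\lambda}\iiint|q\cdot \mathrm n|\,f(v)\mathcal M_1(v_*)\big[\psi(v-2\kappa(q\cdot \mathrm n)\mathrm n)-\psi(v)\big]\dd \mathrm n\dd v_*\dd v .
\]
The kernel of $\cL$ is spanned by a centred Maxwellian $M$ \cite{LT}. We choose units so that $M=(2\pi)^{-3/2}\exp(-|v|^2/2)$.

Let $\cH=L^2(M^{-1}\dd v)$, with scalar product $(\cdot,\cdot)$ and norm $\|\cdot\|$. Let $\cH_\pm$ be the spaces with norms $\|h\|_\pm=\|\la v\ra^{\pm1/2}h\|$. We set $\Pi h=M\int h\dd v$ and $h^\perp=h-\Pi h$. It is known \cite{AL,LMT} that $\cL$ is self-adjoint in $\cH$, has a spectral gap, and is the sum of a bounded operator and of $-\nu(v)$, with $\nu$ comparable to $\la v\ra$. Hence
\begin{equation}\label{gap}
(\cL h,h)\le-c\|h^\perp\|_+^2 .
\end{equation}

We fix an arbitrary number $\tau_1>0$. The constants $c,C$, and those hidden in $\lesssim$ and $O(\cdot)$, depend only on $\tau_1$ and on the bath. We call such constants \emph{absolute}. For $f=f(x,v)$ with density $\rho=\int f\dd v$, let
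\[
[f]^2=\sup_B\int_B\Big(\|f-\rho M\|^2+\sum_{1\le|\alpha|\le5}\|\partial^\alpha f\|^2\Big)\dd x ,
\]
where $B$ runs over the balls of radius one.

\begin{hyp}\label{H}
For a small number $\sigma>0$, the parameters and the initial datum satisfy
\[
0\le\tau\le\tau_1,\qquad |G|+\tau(e^{-2}-1)\le\sigma^2,\qquad f_0\ge0,\qquad \rho_0\le1,\qquad[f_0]\le\sigma .
\]
\end{hyp}

The oscillation of $\rho_0$ is not restricted. For instance, if $\bar\rho$ is any measurable function with values in $[0,1]$, then $f_0=(\varphi_R*\bar\rho)M$ is admissible for $R\ge C/\sigma$.

\subsection{Basic tools}
The first tool is the De Giorgi--Nash--Moser theory \cite[Ch.~III, \S\S8 and 10]{LSU}.

\begin{lemme}[\ttl{Parabolic estimates}]\label{DG}
Let $y$ be a bounded weak solution in $(t_1,t_2)\times\R^3$ of
\[
\partial_ty=\dv(A\nabla y+k)+b\cdot\nabla y+k_0,
\]
where $A,b$ are bounded and measurable, and $A$ is uniformly positive but not necessarily symmetric. There are $\gamma\in(0,1)$ and $C$, depending only on these bounds, such that
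\begin{align}
\|y\|_{C^{\gamma/2,\gamma}_{t,x}}&\le C\big(\|y\|_\infty+\|k\|_\infty+\|k_0\|_\infty+\|\nabla y(t_1)\|_\infty\big),\label{holder}\\
\|y\|_\infty&\le C\Big(\|y(t_1)\|_\infty+\sup_{\Gamma}\big\||y|+|k|+|k_0|\big\|_{L^6(\Gamma)}\Big).\label{moser}
\end{align}
Here $\Gamma$ runs over the intersections of unit cylinders with the domain.
\end{lemme}

The second tool is Kuznetsov's estimate \cite{Ku}, in the form given in \cite[Theorem 2.1]{BP}.

\begin{lemme}[\ttl{Approximate entropy solutions}]\label{Kuz}
Let $j$ be Lipschitz, and let $\rho$ be the entropy solution \cite{Kr} of \eqref{scl} with datum $\bar\rho\in L^\infty\cap BV_{loc}$. Let $w\in L^\infty\cap C([0,T];L^1_{loc})$ satisfy, for all $k\in\R$,
\[
\partial_t|w-k|+\dv\big[\operatorname{sgn}(w-k)(j(w)-j(k))\big]\le\dv\Psi_k,\qquad|\Psi_k|\le\Psi .
\]
For every ball $\mathcal B$ there are a ball $\mathcal B'$ and a constant $C$, depending only on $\mathcal B,T,j$, such that for $t\le T$ and $0<h<1$,
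\[
\|w(t)-\rho(t)\|_{L^1(\mathcal B)}\le C\Big(\|w(0)-\bar\rho\|_{L^1(\mathcal B')}+h|\bar\rho|_{BV(\mathcal B')}+h^{-1}\|\Psi\|_{L^1((0,T)\times\mathcal B')}\Big).
\]
\end{lemme}

\section{Collision operators and steady states}

For $F\in\cH_+$ we set $L_Fh=\cL h-G\cdot\nabla_vh+2Q(F,h)$.

\begin{lemme}[\ttl{Estimates on the collision operator}]\label{coll}
Under Assumption \ref{H},
\begin{gather}
\|Q(f,g)\|_-\lesssim\|f\|_+\|g\|+\|f\|\,\|g\|_+,\qquad\|Q(M,M)\|_-\lesssim\sigma,\label{bil}\\
(L_{\rho M}h,h)\le-c\|h^\perp\|_+^2+C\sigma^2\|h\|_+^2\qquad(0\le\rho\le2).\label{coer}
\end{gather}
\end{lemme}

\begin{proof}
Let $\mathrm d\mu=|q\cdot \mathrm n|M(v)M(v_*)\dd \mathrm n\dd v_*\dd v$. For fixed $\mathrm n$, the map $(v,v_*)\mapsto(v',v_*')$ multiplies both volumes and $|q\cdot \mathrm n|$ by $e$, and it does not increase the energy. Therefore
\begin{equation}\label{push}
\int\Xi(v',v_*')\dd\mu\le e^{-2}\int\Xi(v,v_*)\dd\mu\qquad\text{for all }\Xi\ge0 .
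\end{equation}
Since $\tau e^{-2}\le\tau_1+1$, the Cauchy--Schwarz inequality in $L^2(\mu)$ bounds \eqref{weak} by $C(\|f\|_+\|g\|+\|f\|\|g\|_+)\|M\psi\|_+$. This is the first estimate.

By \eqref{push}, the function $s=Q(M,M)$ satisfies $s\le C\sigma^2\la v\ra M$ and $|s|\lesssim\la v\ra M$. As $\int s=0$, we get $\|s\|_-^2\lesssim\int|s|=2\int s_+\lesssim\sigma^2$.

Finally, let $h=M\psi$ and $\Sigma=\psi+\psi_*$. Then
\[
2(Q(M,h),h)=\frac\tau{4\pi}\int\Sigma(\Sigma'-\Sigma)\dd\mu\le\frac\tau{8\pi}\int(\Sigma'^2-\Sigma^2)\dd\mu\le C\sigma^2\|h\|_+^2
\]
by \eqref{push}. Moreover $-(G\cdot\nabla_vh,h)=\frac12\int (G\cdot v)h^2M^{-1}\dd v$. Adding \eqref{gap} gives \eqref{coer}.
\end{proof}

\begin{propo}[\ttl{Steady states and transport coefficients}]\label{steady}
If $\sigma$ is small, there is a smooth curve $[0,2]\ni\rho\mapsto F_\rho\in\cH_+$ of space homogeneous steady states of \eqref{be}, with $\int F_\rho=\rho$ and with the following properties. Primes denote derivatives in $\rho$.
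\begin{enumerate}
\item[i)] Each derivative of $F_\rho-\rho M$, including the one of order zero, is $O(\sigma)$ in $\cH_+$. In particular $|j'|\lesssim\sigma$.
\item[ii)] For $s\in\cH_-$ there is a unique $h=\cR_\rho s\in\cH_+$ with $\int h=0$ and $-L_{F_\rho}h=s-F_\rho'\int s$. The operator $\cR_\rho:\cH_-\to\cH_+$ and its derivatives in $\rho$ have absolute bounds.
\item[iii)] Let $\cC_kh=\cR_\rho\big((v_k-j_k'(\rho))h\big)$, a bounded operator on $\cH_+$. The symmetric part $D(\rho)$ of the matrix $\big(\int v_i\,\cC_kF'_\rho\dd v\big)_{i,k}$ satisfies $D(\rho)\ge2d\,\mathrm{Id}$, with $d>0$ absolute.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\|F-\rho M\|_+$ be small. By Lemma \ref{coll}, $((\Pi-L_F)h,h)\ge c\|h\|_+^2$ on the space $\{h\in\cH_+:G\cdot\nabla_vh\in\cH_-\}$. The same holds for $G\cdot\nabla_v+\la v\ra$, which maps this space onto $\cH_-$, as one sees by integrating along lines. By the method of continuity, $\Pi-L_F$ is onto as well. Since $\int L_Fh=0$, the operator $L_F$ has a bounded inverse $\cH_-\to\cH_+$ on functions of zero mean.

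Now $\rho M+h$ is a steady state if and only if
\[
-L_{\rho M}h=Q(h,h)+\rho^2Q(M,M)+\rho(G\cdot v)M .
\]
The contraction principle gives a unique small solution of zero mean. It is smooth in $\rho$ and satisfies i). Then ii) follows from the first paragraph.

For iii), let $|\xi|=1$ and $h=\cR_\rho((\xi\cdot v)M)$. By i) and coercivity,
\[
D\xi\cdot\xi=-(L_{F_\rho}h,h)+O(\sigma)\ge c\|h\|_+^2-C\sigma .
\]
On the other hand $1=-\int(\xi\cdot v)L_{F_\rho}h\dd v\lesssim\|h\|_+$.
\end{proof}

We extend $j$ and $D$ smoothly to $\R$, with bounded derivatives, $|j'|\lesssim\sigma$ and $d\le D\le C$.

\begin{nb}[\ttl{The flux is nonlinear}]\label{nonlin}
Let $\tau>0$ and $e=1$. Dividing the equation for $h$ by $|G|$ and letting $G\to0$, we find $j(\rho)=\rho\mu(\rho)G+o(|G|)$, where
\[
\mu(\rho)=(h_\rho,v_1M),\qquad-\cL h_\rho-2\rho Q(M,h_\rho)=v_1M,\qquad\textstyle\int h_\rho=0 .
\]
By self-adjointness, $\mu'=2(Q(M,h_\rho),h_\rho)\le0$. Equality would force $h_\rho/M$ to be a collision invariant, hence by symmetry a multiple of $v_1$. This is impossible, because $M^{-1}\cL(v_1M)=-\frac\kappa\lambda\int|q|q_1\mathcal M_1(v_*)\dd v_*$ grows quadratically. So the mobility $\mu$ decreases strictly. Consequently $j$ is nonlinear for small $G\neq0$ and, by continuity, for $e$ close to $1$.
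\end{nb}

\section{Regularity estimates for the Cauchy problem}

For a solution $f$ with density $\rho\in[0,2]$ we set $g=f-F_\rho$ and
\[
\sE=\|g\|^2+\sum_{1\le|\alpha|\le5}\|\partial^\alpha f\|^2,\qquad
\sD=\sum_{1\le|\alpha|\le5}\|(\partial^\alpha f)^\perp\|_+^2+\sum_{2\le|\alpha|\le5}|\partial^\alpha\rho|^2 .
\]
We define $\sE_+$ like $\sE$, with $\|\cdot\|_+$ in place of $\|\cdot\|$. These are functions of $(t,x)$, and
\begin{equation}\label{Eplus}
\sE_+\lesssim\|g\|_+^2+|\nabla\rho|^2+\sD .
\end{equation}
With $B$ running over unit balls, let
\[
\mathcal N(t)^2=\sup_B\Big(\int_B\sE(t)\dd x+\int_{(t-1)_+}^t\int_B\sE_+\dd x\dd s\Big).
\]

\subsection{Local solutions}

\begin{lemme}[\ttl{Existence for one unit of time}]\label{local}
Suppose that $f(t_1)\ge0$, $\rho(t_1)\le3/2$, and that $a=[f(t_1)]+\sigma$ is small. Then \eqref{be} has a solution $f\ge0$ on $[t_1,t_1+1]$, with $\rho\le2$ and
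\[
\sup_B\Big(\sup_t\int_B\sE+\int_{t_1}^{t_1+1}\!\!\int_B\sE_+\Big)\lesssim a^2 .
\]
It is the only nonnegative solution with this datum such that $\sup_{t,x}\|f\|<\infty$.
\end{lemme}

\begin{proof}
Let $\rho^\flat=\varphi*\rho(t_1)$. The function $h=f-\rho^\flat M$ must solve
\[
\partial_th+v\cdot\nabla h-L_{\rho^\flat M}h=Q(h,h)+s,\qquad s=(\rho^\flat G-\nabla\rho^\flat)\cdot vM+(\rho^\flat)^2Q(M,M).
\]
Uniformly in $B$, the datum $h(t_1)$ is $O(a)$ in $H^5(B;\cH)$, and $s$ is $O(a)$ in $H^5(B;\cH_-)$. Perform the $H^5$ energy estimate for the left-hand side with the weights $\omega=\exp(-\la(x-x_0)/L\ra)$, where $L$ is a large absolute constant. By \eqref{coer}, the inverse of this operator maps $L^2_tH^5(B;\cH_-)$ into $L^\infty_tH^5(B;\cH)\cap L^2_tH^5(B;\cH_+)$, when all norms are taken uniformly in $B$. By \eqref{bil} and since $H^5(B)$ is an algebra, the contraction principle gives a solution of size $O(a)$.

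For positivity we use the classical $L^1$ argument, as in \cite[Section 4]{BCL}. Let $f_\pm$ be the positive and negative parts of $f$. Since $\la v'\ra^2+\la v_*'\ra^2\le\la v\ra^2+\la v_*\ra^2$, the loss term cancels the highest moment of $f_-$ in the gain term, and
\[
-\int_{\{f<0\}}Q(f,f)\la v\ra^2\dd v\lesssim\int|f|\la v\ra^3\dd v\int f_-\la v\ra^2\dd v .
\]
The bath contributes at most $\int f_-(C-c\la v\ra^3)\dd v$. For large $L$ this absorbs the term $v\cdot\nabla\omega$ produced by the transport. Gronwall's lemma gives $\iint\omega\la v\ra^2f_-=0$. The same computation for the modulus of the difference of two nonnegative solutions gives uniqueness.
\end{proof}

From now on, until the end of Section 5, we assume that $f$ is a nonnegative solution on $[0,n]$, for some integer $n\ge1$, and that
\begin{equation}\label{boot}
\mathcal N(t)\le\delta,\qquad\rho(t,\cdot)\le2\qquad(0\le t\le n).
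\end{equation}
The number $\delta$ is small and $\sigma$ is much smaller. No constant depends on $n$. By Lemma \ref{local}, $\mathcal N\lesssim\sigma$ on $[0,1]$. For $t\ge1$ we set
\[
\Omega(t,x)^2=\int_{t-1}^t\Big(\|g\|_+^2+\sum_{1\le|\alpha|\le3}\|\partial^\alpha f\|_+^2\Big)(s,x)\dd s .
\]
Sobolev's inequality gives $\Omega\lesssim\delta$.

\subsection{An equation for the density}
The next statement is an exact form of the Chapman--Enskog expansion. It is essential that all remainders which are linear in $\Omega$ carry three derivatives.

\begin{propo}[\ttl{Macroscopic equation}]\label{macro}
There are smooth functions $B_{ikl}$ on $\R$, with absolute bounds, and fields $u,N,W$ on $[1,n]\times\R^3$ such that
\begin{gather}
\partial_tu+\dv\big(j(u)-D(u)\nabla u+N\big)+\partial_{ikl}X_{ikl}=0,\qquad X_{ikl}=B_{ikl}(u)+W_{ikl},\label{ueq}\\
|u-\rho|+|\nabla u|+|W|+|\nabla W|\lesssim\Omega,\qquad|N|\lesssim\Omega^2 .\label{ubounds}
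\end{gather}
Moreover $u(1)=\varphi*\rho_0+\dv Z_1$, with $|Z_1|+|\nabla Z_1|\lesssim\sigma$.
\end{propo}

\begin{proof}
Let $\bar f(t)=\int_{t-1}^tf\dd s$, $\varrho=\int\bar f\dd v$ and $\bar g=\bar f-F_\varrho$. Since $\partial_t\rho=-\int v\cdot\nabla f\dd v$, we have $|\partial^\alpha(\rho(s)-\varrho(t))|\lesssim\Omega$ for $t-1\le s\le t$ and $|\alpha|\le2$. It follows that $\|\partial^\alpha\bar g\|_+\lesssim\Omega$ for $|\alpha|\le3$. Averaging \eqref{be} in time gives
\begin{equation}\label{avg}
\partial_t\bar f+v\cdot\nabla\bar f=L_{F_\varrho}\bar g+N_0,\qquad
N_0=Q(\bar g,\bar g)+\int_{t-1}^tQ\big(f(s)-\bar f,f(s)-\bar f\big)\dd s .
\end{equation}
By \eqref{bil}, $\|N_0\|_-+\|\nabla N_0\|_-\lesssim\Omega^2$.

Below, $F',j',\cR,\cC_k$ are evaluated at $\varrho(t,x)$, and $\simeq$ denotes equality up to $O(\Omega^2)$. Let $\cD_t=\partial_t+j'\cdot\nabla$. Then $\cD_t\varrho=-\dv\int v\bar g\dd v$, so $\nabla\varrho$, $\cD_t\varrho$ and their gradients are $O(\Omega)$. Hence, on expressions which are linear in $\bar g$, we may commute $\cR$ and $\cC_k$ with $\cD_t$ and $\nabla$, and $\cD_t$ with $\nabla$, at the cost of $O(\Omega^2)$.

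Apply $\cR$ to \eqref{avg}, writing $\partial_t+v\cdot\nabla=\cD_t+(v-j')\cdot\nabla$. Since $\cR F'=0$, we obtain in $\cH_+$
\begin{equation}\label{CE}
\bar g\simeq-\cC_kF'\,\partial_k\varrho-\cD_t(\cR\bar g)-\partial_k(\cC_k\bar g).
\end{equation}
The gradient of the error is also $O(\Omega^2)$. We may therefore insert \eqref{CE} into its own last term. Integrating against $v_i$, we find
\[
\int v_i\bar g\dd v\simeq-\Big(\int v_i\cC_kF'\Big)\partial_k\varrho+\cD_tY_i+\partial_{kl}\Big(B_{ikl}(\varrho)+\int v_i\cC_l\cC_k\bar g\Big),
\]
where
\[
B'_{ikl}=\int v_i\cC_l\cC_kF'\dd v,\qquad Y_i=\int v_i\big(\partial_l(\cC_l\cR\bar g)-\cR\bar g\big)\dd v .
\]
We extend $B$ smoothly to $\R$. The field $Y$ and its derivatives up to order two are $O(\Omega)$.

We insert this expression in $\partial_t\varrho+\dv(j(\varrho)+\int v\bar g)=0$. The antisymmetric part of the diffusion matrix gives a divergence free flux and disappears. Set $u=\varrho+\dv Y$. We have
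\begin{gather*}
\dv\cD_tY=\partial_t\dv Y+\dv\big(j'\dv Y+(Y\cdot\nabla)j'-Y\dv j'\big),\\
j(\varrho)+j'\dv Y\simeq j(u),\qquad D_{ik}(\varrho)\partial_k\varrho\simeq D_{ik}(u)\partial_ku-\partial_{kl}\big(D_{ik}(\varrho)Y_l\big).
\end{gather*}
This gives \eqref{ueq} and \eqref{ubounds}, with
\[
W_{ikl}=\int v_i\cC_l\cC_k\bar g\dd v+D_{ik}(\varrho)Y_l+B_{ikl}(\varrho)-B_{ikl}(u).
\]
Finally, one can take
\[
Z_1=Y(1)-\int_0^1(1-s)\!\int vf(s)\dd v\dd s+\int_0^1\!\!\int\varphi(y)\,y\,\big(\rho_0(\cdot-sy)-\rho_0\big)\dd y\dd s .
\]
Each term is $O(\sigma)$, together with its gradient.
\end{proof}

\subsection{Weighted energy estimates}
We call a positive integrable weight $\omega(t,x)$ \emph{$L$-slow} if $|\nabla\omega|\le\omega/L$ and $|\partial_t\omega|\le\omega/L^2$.

\begin{propo}[\ttl{Control by the macroscopic gradient}]\label{slave}
There are absolute constants $L_*$ and $\theta_0>0$ with the following property. If $L\ge L_*$, $\delta+\sigma\le L^{-2}$ and $\omega$ is $L$-slow, then for $1\le t\le n$,
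\begin{multline}\label{slaving}
L^2\sum_{1\le|\alpha|\le5}\int\omega\|\partial^\alpha f\|^2(t)+L^2\int_0^t\!\!\int\omega\sD+\int_1^t\!\!\int\omega\Omega^2\\
\lesssim\int_1^t\!\!\int\omega|\nabla\varphi_{\theta_0L}*u|^2+L^2\sigma^2\int\omega(0).
\end{multline}
\end{propo}

\begin{proof}
\textit{Step 1.} For $1\le|\alpha|\le5$, the function $h=\partial^\alpha f$ solves
\[
\partial_th+v\cdot\nabla h=L_{\rho M}h+r_\alpha,\qquad r_\alpha=2Q(f-\rho M,h)+\sum_{0<\beta<\alpha}\binom\alpha\beta Q(\partial^\beta f,\partial^{\alpha-\beta}f).
\]
Recall that $f-\rho M=g+O(\sigma)$ in $\cH_+$. In each product, one factor carries at most two derivatives and can be estimated in $L^\infty(B)$. We use \eqref{bil}, and apply \eqref{boot} to the factor measured in $\cH$. This gives $\int_B\|r_\alpha\|_-^2\lesssim(\sigma+\delta)^2\int_B\sE_+$.

The transport term contributes
\[
\Big|\nabla\omega\cdot\int vh^2M^{-1}\dd v\Big|\lesssim L^{-1}\omega\big(|\partial^\alpha\rho|\,\|h^\perp\|+\|h^\perp\|_+^2\big).
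\]
By \eqref{coer} and Young's inequality,
\begin{equation}\label{e1}
\frac{\mathrm d}{\mathrm dt}\int\omega\|h\|^2+c\int\omega\|h^\perp\|_+^2\lesssim L^{-2}\int\omega\sE_+ .
\end{equation}

\textit{Step 2.} We add the usual cross term of hypocoercivity theory (see, e.g., \cite{DMS}). For $1\le|\alpha|\le4$, let $J=\int vh\dd v$. Since $Q$ conserves momentum,
\[
\partial_t\partial^\alpha\rho=-\dv J,\qquad\partial_tJ+\nabla\partial^\alpha\rho=-\dv\int v\otimes v\,h^\perp+\int v\cL h^\perp+G\,\partial^\alpha\rho .
\]
Therefore
\[
\frac{\mathrm d}{\mathrm dt}\int\omega J\cdot\nabla\partial^\alpha\rho+\frac12\int\omega|\nabla\partial^\alpha\rho|^2\lesssim\int\omega\big(\|h^\perp\|^2+\|\nabla h^\perp\|^2+\sigma^2\sE\big).
\]
Add a small multiple of these inequalities to the sum of the inequalities \eqref{e1}. We obtain a functional $\mathcal E$, comparable to $\sum_{1\le|\alpha|\le5}\int\omega\|\partial^\alpha f\|^2$, such that
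\begin{equation}\label{e2}
\mathcal E'+c\int\omega\sD\lesssim L^{-2}\int\omega\sE_+ .
\end{equation}

\textit{Step 3.} The function $g$ has zero mean and solves
\[
\partial_tg=L_{F_\rho}g+Q(g,g)-v\cdot\nabla f-F'_\rho\partial_t\rho .
\]
Since $\|g\|\lesssim\delta$, we have at each point $x$
\begin{equation}\label{e3}
\partial_t\|g\|^2+c\|g\|_+^2\lesssim\|\nabla f\|_+^2\lesssim|\nabla\rho|^2+\sD .
\end{equation}
Multiply \eqref{e3} by $C L^{-2}\omega$, with $C$ large, integrate, and add the result to \eqref{e2}. Using \eqref{Eplus}, we get for large $L$
\begin{equation}\label{e4}
L^2\mathcal E(t)+L^2\int_0^t\!\!\int\omega\sD+\int_0^t\!\!\int\omega\sE_+\lesssim\int_1^t\!\!\int\omega|\nabla\rho|^2+L^2\sigma^2\int\omega(0).
\end{equation}
The left-hand side controls $\int_1^t\!\int\omega\Omega^2$. Finally, let $r=\theta_0L$ and write
\[
\nabla\rho=(\nabla\rho-\varphi_r*\nabla\rho)+\nabla\varphi_r*(\rho-u)+\nabla\varphi_r*u .
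\]
By \eqref{ubounds},
\[
\int\omega|\nabla\rho|^2\lesssim\int\omega\big(\theta_0^2L^2\sD+r^{-2}\Omega^2+|\nabla\varphi_r*u|^2\big).
\]
We take $\theta_0$ small and then $L_*$ large. The first two terms are then absorbed in \eqref{e4}.
\end{proof}

\section{Shadowing of the density}

We use two large constants $K$ and $\Lambda$, and set $S=\Lambda\delta$. The order of the choices is: first $K$, then $\Lambda$, then $\delta$, and last $\sigma$.

\subsection{The controlled equation}
Let $\eta=\sigma/n$. We define $w$ on $[1,n]\times\R^3$ by
\begin{equation}\label{weq}
\partial_tw+\dv\big(j(w)-D(w)\nabla w+\Phi\big)=0,\qquad w(1)=\varphi*\rho_0,
\end{equation}
where
\[
\Phi=-K(V-\eta)\zeta,\qquad V=\sqrt{\eta^2+|\nabla w|^2}.
\]
The vector field $\zeta$ is specified below. It is smooth, $K|\zeta|\le d/2$, and the derivatives of $K\zeta$ have absolute bounds. Since $0\le V-\eta\le|\nabla w|$,
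\begin{equation}\label{sign}
\big(D(w)\nabla w-\Phi\big)\cdot\nabla w\ge\tfrac d2|\nabla w|^2 .
\end{equation}

\begin{lemme}[\ttl{Bounds on the shadow}]\label{wlemma}
For any such $\zeta$, equation \eqref{weq} has a smooth solution. It satisfies $\inf\rho_0\le w\le\sup\rho_0$ and $V\lesssim\sigma^\gamma$, with $\gamma>0$ absolute.
\end{lemme}

\begin{proof}
The derivative of $D(w)\nabla w-\Phi$ with respect to $\nabla w$ is $A=D(w)+K\zeta\otimes\nabla w/V\ge d/2$. So the equation is smooth and uniformly parabolic, and constants solve it. Existence, with bounded derivatives on finite time intervals, and the maximum principle are classical \cite[Ch.~V, Theorem 8.1]{LSU}.

We can write $\partial_tw=\dv(\tilde A\nabla w)-j'(w)\cdot\nabla w$, with $\tilde A$ bounded and $\tilde A\ge d/2$. Moreover $|j'|+|\nabla w(1)|\lesssim\sigma$. Apply \eqref{holder} in the variables $(\sigma^2t,\sigma x)$. The oscillation of $w$ on cylinders of bounded size is then $O(\sigma^\gamma)$. By the local energy inequality, $\|\nabla w\|_{L^2(\Gamma)}\lesssim\sigma^\gamma$ on unit cylinders.

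Each derivative $y=\partial_lw$ solves $\partial_ty=\dv(A\nabla y+k)$, where $|k|\lesssim|\nabla w|$ as long as $|\nabla w|\le1$. On this time interval, \eqref{moser} and interpolation give
\[
\|\nabla w\|_\infty\lesssim\sigma+\sigma^{\gamma/3}\|\nabla w\|_\infty^{2/3}.
\]
So $|\nabla w|\lesssim\sigma^\gamma$ on that interval, and by continuity on all of $[1,n]$.
\end{proof}

Let $z=u-w$, $b=j'(w)$ and $a=D(w)$, and let $\mathbb D$ be a primitive of $D$. Subtracting \eqref{weq} from \eqref{ueq}, we get
\begin{equation}\label{zeq}
\partial_tz+\dv(bz)-\partial_{kl}(a_{kl}z)=\partial_i\Theta_i,
\end{equation}
where
\[
\Theta_i=\Phi_i-N_i-\big(j(u)-j(w)-bz\big)_i+\partial_k\big(\mathbb D(u)-\mathbb D(w)-az\big)_{ik}-\partial_{kl}X_{ikl}.
\]
We define a vector field $Z$ by the linear parabolic system
\begin{equation}\label{Zeq}
\partial_tZ_i+\dv(bZ_i)-\partial_{kl}(a_{kl}Z_i)=Z\cdot\nabla b_i-\partial_k(Z\cdot\nabla a_{ik})+\Theta_i,\qquad Z(1)=Z_1 .
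\end{equation}
The first two terms on the right are chosen so that $\dv Z$ solves \eqref{zeq}. The coefficients of \eqref{zeq} are smooth and the initial values agree. Hence
\begin{equation}\label{pot}
u-w=\dv Z .
\end{equation}

It remains to close the loop. Extend $Z$ by $Z_1$ for $t\le1$. Let $\hat Z$ be the projection of $Z$ onto the ball of radius $d/(2K)$. We take $\zeta=\vartheta*\hat Z$, where $\vartheta(t,x)$ is a fixed smooth probability density supported in $\{1\le t\le2,\ |x|\le1\}$. Because of the time delay, $\zeta$, $w$ and $Z$ are defined successively on $[1,2]$, $[2,3]$, and so on. By Lemma \ref{DG}, $\|Z(t)\|_\infty$ is continuous in $t$.

\begin{propo}[\ttl{Uniform shadowing}]\label{shadow}
There are absolute constants $K$ and $\Lambda$ such that, if $\delta$ is small and $\sigma$ is small depending on $\delta$, then $|Z|\le S$ on $[1,n]\times\R^3$.
\end{propo}

The proof occupies the rest of this section. Since $|Z_1|\lesssim\sigma$, it is enough to assume that
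\begin{equation}\label{bootZ}
|Z|\le S\quad\text{on }[1,t_0]\times\R^3
\end{equation}
and to deduce that $|Z(t_0,x_0)|\le S/2$ for every $x_0$. Double integrals are taken over $[1,t_0]\times\R^3$.

\subsection{Estimates on the potential}
Let $U=|z|+\Omega$. Since $z=\dv Z$ and $|\nabla z|\lesssim\delta$, we have $U\lesssim S$. We may assume that $V\le S^4$. Equation \eqref{Zeq} has the form
\begin{equation}\label{Zeq2}
\partial_tZ_i+b\cdot\nabla Z_i-\dv(a\nabla Z_i)=\Phi_i+\Sigma_i+\partial_k\Sigma_{ik}-\partial_{kl}X_{ikl},
\end{equation}
with $|\Sigma_i|+|\Sigma_{ik}|\lesssim SV+U^2$ and $|\nabla X|\lesssim\Omega\lesssim S/\Lambda$.

Apply \eqref{holder} to $Z/S$ in the variables $(t/\Lambda^2,x/\Lambda)$. If $\Lambda^2S\le1$, the rescaled drift, sources and initial gradient are all $O(1)$. Hence, decreasing $\gamma$ if necessary, we have for $t,t'\le t_0$
\begin{equation}\label{modulus}
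|Z(t,x)-Z(t',x')|\lesssim S\Lambda^{-\gamma}\big(|x-x'|+|t-t'|^{1/2}\big)^\gamma,\qquad|Z-\zeta|\lesssim S\Lambda^{-\gamma}.
\end{equation}
For the second bound we used that $\hat Z=Z$ when $S\le d/(2K)$.

Let $p(t,x)$ be a smooth positive weight, integrable in $x$, such that $\log p$ has bounded derivatives. We set
\[
\mathcal Ap=\partial_tp+\dv(bp)+\dv(a\nabla p),\qquad m=\frac{|\nabla p|}p+\Big(\frac{|\nabla^2p|}p\Big)^{1/2}.
\]
Let $L_0$ be a large absolute constant, fixed in the next proof. Let $\chi$ be the probability density proportional to $\exp(-\la x/L_0^2\ra)$.

\begin{lemme}[\ttl{Weighted energy inequality}]\label{energy}
Assume \eqref{bootZ}, and suppose that $P=\chi*p$ satisfies $|\partial_tP|\le P/L_0^2$. Then
\begin{multline}\label{Zen}
\int p|Z|^2(t_0)+c\iint p\big(|\nabla Z|^2+\Omega^2\big)\\
\le\iint\big(|Z|^2\mathcal Ap+2p\,Z\cdot\Phi\big)+CS^2\iint p(V+m^4)+C\sigma^2\int p(1).
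\end{multline}
\end{lemme}

\begin{proof}
Multiply \eqref{Zeq2} by $2pZ_i$ and integrate. For the dispersive term we write
\begin{multline*}
-\int pZ_i\partial_{kl}X_{ikl}=\int p\,\partial_kZ_i\,\partial_lX_{ikl}+\int Z_i\,\partial_kp\,\partial_lB_{ikl}(w)\\
-\int\partial_l(Z_i\partial_kp)\big(X_{ikl}-B_{ikl}(w)\big),
\end{multline*}
and we note that $|X-B(w)|\lesssim U$. The terms coming from $\Sigma$ and $X$ are thus bounded by a constant times the integral of $p$ against
\[
(SV+U^2)(S+|\nabla Z|+Sm)+|\nabla Z|\Omega+SmV+(Sm^2+m|\nabla Z|)U .
\]
Let $\theta\in(0,1)$. Since $U\lesssim S$ and $V\le S^4$, Young's inequality gives
\begin{gather*}
SmV\le S^2V+S^2m^4,\qquad Sm^2U\le\theta U^2+C_\theta S^2m^4,\\
m|\nabla Z|U\le\theta(|\nabla Z|^2+U^2)+C_\theta S^2m^4,\\
U^2(S+|\nabla Z|+Sm)\lesssim S(U^2+|\nabla Z|^2)+S^2m^4,\\
(SV+\Omega)|\nabla Z|\le\theta|\nabla Z|^2+C_\theta(S^2V+\Omega^2).
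\end{gather*}
Also $U\lesssim|\nabla Z|+\Omega$ by \eqref{pot}. We fix $\theta$ small and take $S\le\theta$. We then obtain \eqref{Zen}, except that $\iint p\Omega^2$ stands on the right-hand side, with an absolute factor which does not depend on $L_0$.

To estimate this term, extend $P$ by $P(1)$ on $[0,1]$. It is an $L_0$-slow weight. Since $u=w+z$, Proposition \ref{slave} gives
\[
\iint P\Omega^2\lesssim\iint P\big(V^2+L_0^{-2}z^2\big)+L_0^2\sigma^2\int p(1).
\]
We now compare $P$ with $p$. For $s,s'\ge0$ we have $(s-2s')_+\lesssim|s^{1/4}-s'^{1/4}|^4$. Therefore
\[
\int(p-2P)_++\int(P-2p)_+\lesssim\int\chi(y)|y|^4\dd y\int|\nabla p^{1/4}|^4\lesssim L_0^8\int pm^4 .
\]
Since $\Omega$, $V$ and $z$ are $O(S)$, it follows that
\[
\iint p\Omega^2\lesssim L_0^{-2}\iint p|\nabla Z|^2+L_0^8S^2\iint p(V+m^4)+L_0^2\sigma^2\int p(1).
\]
Choosing $L_0$ large proves the lemma.
\end{proof}

\subsection{The adjoint equation}
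We now let $p$ solve the backward problem
\begin{equation}\label{peq}
\mathcal Ap=2KVp\quad\text{on }[1,t_0],\qquad p(t_0,x)=c\Lambda^{-3/2}\exp\big(-\la(x-x_0)/\sqrt\Lambda\ra\big),
\end{equation}
where $c$ is such that $\int p(t_0)=1$. The quotient $p/p(t_0)$ solves a uniformly parabolic equation with smooth bounded coefficients. So $p>0$ and $\log p$ has bounded derivatives. Integration of \eqref{peq} gives
\begin{equation}\label{mass}
\int p(1)+2K\iint Vp=1 .
\end{equation}
Convolving \eqref{peq} with $\chi$ gives $|\partial_tP|\lesssim(L_0^{-4}+K\sigma^\gamma)P$. Thus Lemma \ref{energy} applies.

The next lemma is a variant of the classical computation of the dissipation of Fisher information along the heat flow \cite{MK}. The point is that the bound does not depend on $t_0$.

\begin{lemme}[\ttl{Fisher information estimate}]\label{fisher}
The solution of \eqref{peq} satisfies $\iint pm^4\lesssim\Lambda^{-1}+K\sigma^\gamma$.
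\end{lemme}

\begin{proof}
Let $s=t_0-t$, $\ell=\log p$ and $I=\int p|\nabla\ell|^2$. Then $I'=-\int(2\Delta\ell+|\nabla\ell|^2)\partial_sp$, and
\[
\partial_sp=a_{kl}\partial_{kl}p+b\cdot\nabla p+\big(\partial_ka_{kl}\,\partial_l\ell+\dv b-2KV\big)p .
\]
The first term contributes to $I'$ the quantity
\[
-2\int p\,a_{kl}\,\partial_{ik}\ell\,\partial_{il}\ell+2\int\partial_i\ell\,\partial_ia_{kl}\,\partial_{kl}p-\int\partial_ka_{kl}\,\partial_l\big(p|\nabla\ell|^2\big).
\]
The second term contributes $\int p\,\partial_kb_i\,(2\partial_i\ell\,\partial_k\ell-|\nabla\ell|^2\delta_{ik})$. Since $|\nabla a|+|\nabla b|\lesssim V$, we conclude that
\[
I'+2d\int p|\nabla^2\ell|^2\lesssim\int pV(m^3+Km^2).
\]
Next, $\int p|\nabla\ell|^4=-\int p\dv(|\nabla\ell|^2\nabla\ell)\lesssim\int p|\nabla\ell|^2|\nabla^2\ell|$. Hence $\int pm^4\lesssim\int p|\nabla^2\ell|^2$. By Young's inequality,
\[
I'+c\int pm^4\lesssim K^2\int pV^2\lesssim K^2\sigma^\gamma\int pV .
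\]
We integrate in $s$, and use \eqref{mass} together with $I(0)\le\Lambda^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shadow}]
With the weight \eqref{peq}, the feedback cancels the first term on the right of \eqref{Zen} up to small errors:
\[
|Z|^2\mathcal Ap+2p\,Z\cdot\Phi=2KVp\,Z\cdot(Z-\zeta)+2K\eta\,p\,Z\cdot\zeta .
\]
We use \eqref{modulus}, \eqref{mass}, $\int p(t)\le1$ and $\eta t_0\le\sigma$. The integral of this expression is then $O\big(S^2(\Lambda^{-\gamma}+K\sigma)\big)$. By Lemmas \ref{energy} and \ref{fisher},
\[
\int p|Z|^2(t_0)\lesssim S^2\big(K^{-1}+\Lambda^{-\gamma}+K\sigma^\gamma\big)+\sigma^2 .
\]
The density $p(t_0)$ has width $\sqrt\Lambda$. So, by \eqref{modulus}, $|Z(t_0,x_0)|^2$ obeys the same bound. This bound is at most $S^2/4$ if $K$ and $\Lambda$ are large and $\sigma$ is small.
\end{proof}

\section{Global solutions and convergence to the entropy solution}

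We can now remove the hypothesis \eqref{boot}.

\begin{theo}[\ttl{Global solutions with large variations of density}]\label{global}
For every bath and every $\tau_1>0$ there is $\sigma>0$ with the following property. Under Assumption \ref{H}, equation \eqref{be} has a global nonnegative solution on $\R^3\times\R^3$, and
\[
\rho\le2,\qquad\sup_{t\ge0}\,[f(t)]+\sup_{t,x}\|f(t,x,\cdot)\|\le C .
\]
It is unique among the nonnegative solutions for which $\sup_x\|f\|$ is locally bounded in time.
\end{theo}

\begin{proof}
We prove \eqref{boot} for all $n$ by induction. For $n=1$ it follows from Lemma \ref{local}. Assume it for some $n$. Let $L\ge L_*$ be a constant, chosen after $\Lambda$ and before $\delta$. For $1\le t_0\le n$ and $x_0\in\R^3$, apply Proposition \ref{slave} on $[0,t_0]$ with
\[
\omega=\exp\big(-\la(x-x_0)/L\ra-(t_0-t)/L^2\big),\qquad\iint\omega\lesssim L^5 .
\]
By \eqref{pot}, Lemma \ref{wlemma} and Proposition \ref{shadow},
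\[
|\nabla\varphi_{\theta_0L}*u|\lesssim\sigma^\gamma+SL^{-2}.
\]
For small $\sigma$, the right-hand side of \eqref{slaving} is therefore $O(S^2L)$. On the unit ball $B$ centred at $x_0$ we obtain
\[
\sum_{1\le|\alpha|\le5}\int_B\|\partial^\alpha f(t_0)\|^2+\int_{t_0-1}^{t_0}\int_B\sD\lesssim S^2/L .
\]
Hence the right-hand side of \eqref{e3} has integral $O(S^2/L)$ on every unit cylinder. Gronwall's lemma gives the same bound for the terms of $\mathcal N^2$ which contain $g$. We have shown that
\[
\mathcal N(t)\lesssim\Lambda\delta/\sqrt L\qquad(0\le t\le n).
\]
In addition, $\rho\le w+CU\le1+CS\le3/2$. So Lemma \ref{local} applies at $t_1=n$, with $a\lesssim\Lambda\delta/\sqrt L+\sigma$. If $L$ is a large enough multiple of $\Lambda^2$, it gives \eqref{boot} on $[0,n+1]$.
\end{proof}

We now fix $\tau$, $e$ and $G$ as in Theorem \ref{global}. For $0<\ep<1$, let $f_\ep$ be the solution issued from a datum $f_{0,\ep}$ which satisfies Assumption \ref{H}. In macroscopic variables, $f^\ep(t,x,v)=f_\ep(t/\ep,x/\ep,v)$ solves
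\[
\partial_tf^\ep+v\cdot\nabla_xf^\ep=\frac1\ep\big(\tau\Q(f^\ep,f^\ep)+\cL f^\ep-G\cdot\nabla_vf^\ep\big).
\]
We denote its initial density by $\rho_0^\ep(x)=\int f_{0,\ep}(x/\ep,v)\dd v$. Every measurable $\bar\rho:\R^3\to[0,1]$ is a limit of such densities: take $f^\ep(0)=(\varphi_{R\ep}*\bar\rho)M$ with $R=C/\sigma$.

\begin{theo}[\ttl{Hydrodynamic limit through shocks}]\label{main}
Suppose that $\rho_0^\ep\to\bar\rho$ in $L^1_{loc}(\R^3)$. Let $\rho$ be the Kruzhkov entropy solution of \eqref{scl} with datum $\bar\rho$. Then
\[
f^\ep\longrightarrow F_\rho\qquad\text{in }L^2_{loc}\big([0,\infty)\times\R^3;\cH\big).
\]
If moreover $\bar\rho\in BV_{loc}$, then for every $T>0$ and every ball $\mathcal B$ there are a ball $\mathcal B'$ and a constant $C$, independent of $\ep$, such that
\[
\int_0^T\!\!\int_{\mathcal B}\|f^\ep-F_\rho\|\dd x\dd t\le C\big(\ep^{1/4}+\|\rho_0^\ep-\bar\rho\|_{L^1(\mathcal B')}\big).
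\]
\end{theo}

\begin{proof}
Constants may now depend on $T\ge1$. Construct $u$, $w$ and $Z$ for $f_\ep$, with $n=\lceil T/\ep\rceil+2$. Let $p=\exp(-\la\ep x\ra)$, and let double integrals be taken over $[1,n]\times\R^3$. Then $\iint p\lesssim\ep^{-4}$.

Multiply \eqref{weq} by $pw$ and use \eqref{sign}. This gives $\iint p|\nabla w|^2\lesssim\ep^{-3}$. Since $\eta\le\ep$, it follows that
\begin{equation}\label{weakBV}
\iint pV\lesssim\ep^{-7/2}.
\end{equation}
For this weight, $m\lesssim\ep$ and $|\mathcal Ap|\lesssim(V+\ep)p$. Lemma \ref{energy} gives $\iint p(|\nabla Z|^2+\Omega^2)\lesssim\ep^{-7/2}$. By \eqref{ubounds} and \eqref{pot},
\[
\|f_\ep-F_w\|\lesssim\|g\|+\Omega+|\nabla Z| .
\]
Thus the function $w^\ep(t,x)=w(t/\ep,x/\ep)$ satisfies
\begin{equation}\label{close}
\int_\ep^T\!\!\int\exp(-\la x\ra)\,\|f^\ep-F_{w^\ep}\|^2\dd x\dd t\lesssim\ep^{1/2}.
\end{equation}

Next, multiply \eqref{weq} by $\beta'(w)$, where $\beta$ is a smooth convex approximation of $|\cdot-k|$. By \eqref{sign}, the term containing $\beta''$ has the good sign. In the limit, $w^\ep$ satisfies the inequalities of Lemma \ref{Kuz}, with $\Psi=C|\nabla w|(t/\ep,x/\ep)$. By \eqref{weakBV}, $\Psi=O(\ep^{1/2})$ in $L^1_{loc}$. Moreover $w^\ep(\ep)=\varphi_\ep*\rho_0^\ep$.

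Let $\bar\rho\in BV_{loc}$. We apply Lemma \ref{Kuz} to $w^\ep(\cdot+\ep)$ with $h=\ep^{1/4}$. The time shift, the mollification and the interval $[0,\ep]$ each cost $O(\ep)$. Together with \eqref{close}, this proves the error estimate.

For general $\bar\rho$, we apply this estimate to $BV_{loc}$ approximations of $\bar\rho$ and use the local $L^1$ stability of entropy solutions \cite{Kr}. This gives convergence in $L^1_{loc}$. Convergence in $L^2_{loc}$ follows, because $\|f^\ep\|$ is bounded.
\end{proof}

\section{The diffusive limit}

If $G=0$, then $F_\rho$ is radial, by the uniqueness in the proof of Proposition \ref{steady}. Hence $j=0$ and $D(\rho)$ is a scalar. The density then evolves on the time scale $\ep^{-2}$.

\begin{theo}[\ttl{Nonlinear diffusion}]\label{diff}
In the setting of Section 6, let $G=0$, and suppose that $\rho_0^\ep\rightharpoonup\bar\rho$ weakly-$*$ in $L^\infty$. If $\sigma$ is small enough, then
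\[
f_\ep(t/\ep^2,x/\ep,\cdot)\longrightarrow F_{\rho(t,x)}\qquad\text{in }L^2_{loc}\big([0,\infty)\times\R^3;\cH\big).
\]
Here $\rho$ is the unique bounded solution, with $\nabla\rho\in L^2_{loc}([0,\infty)\times\R^3)$, of
\[
\partial_t\rho=\dv\big(D(\rho)\nabla\rho\big),\qquad\rho(0)=\bar\rho .
\]
\end{theo}

\begin{proof}
Let $L$ be a large absolute constant. We may assume that $\delta+\sigma\le L^{-2}$. Let $\bar u=\varphi_{\theta_0L}*u$ and $\omega=\exp(-\la\ep x\ra)$, with $\ep\le1/L$. Convolving \eqref{ueq}, we get
\[
\partial_t\bar u=\dv\big(D(\bar u)\nabla\bar u+R\big),\qquad\int\omega|R|^2\lesssim L^{-2}\int\omega\Omega^2 .
\]
Indeed, $D(u)$ varies by $O(L\delta)$ on the support of the mollifier, $|N|\lesssim\delta\Omega$, and one of the two derivatives in $\partial_{kl}X_{ikl}$ can be put on the mollifier.

Multiply by $\omega\bar u$ and integrate over $1\le t\le T/\ep^2$. With constants depending on $T$ only in the first term,
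\[
\iint\omega|\nabla\bar u|^2\le C_T\ep^{-3}+CL^{-2}\iint\omega\Omega^2 .
\]
By Proposition \ref{slave}, $\iint\omega\Omega^2\lesssim\iint\omega|\nabla\bar u|^2+\ep^{-3}$. For large $L$ we conclude that $\iint\omega\Omega^2\le C_T\ep^{-3}$.

In the macroscopic variables $(\ep^2t,\ep x)$, this says that $\Omega=O(\ep)$ in $L^2_{loc}$. In these variables, $u$ is therefore bounded in $L^2_tH^1_{loc}$, $f_\ep-F_u\to0$ in $L^2_{loc}$ (with $F$ extended to a Lipschitz curve on $\R$), and \eqref{ueq} reads
\[
\partial_tu-\Delta\mathbb D(u)=-\ep^{-1}\dv N-\ep\,\partial_{ikl}X_{ikl}.
\]
Here $N=O(\ep^2)$ in $L^1_{loc}$ and $X$ is bounded. By the Aubin--Lions lemma, a subsequence of $u$ converges in $L^2_{loc}$ to a solution $\rho$ of the diffusion equation. Its datum is $\bar\rho$, by the last assertion of Proposition \ref{macro}.

Two such solutions satisfy $\partial_t|\rho-\tilde\rho|\le\Delta|\mathbb D(\rho)-\mathbb D(\tilde\rho)|$. Testing with $\exp(-\la x\ra)$ shows that they coincide. Hence the whole family converges.
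\end{proof}

\begin{thebibliography}{99}
\bibitem{ALT} R. Alonso, B. Lods, I. Tristani, \emph{Fluid dynamic limit of Boltzmann equation for granular hard-spheres in a nearly elastic regime}, arXiv:2008.05173.
\bibitem{AL} L. Arlotti, B. Lods, \emph{Integral representation of the linear Boltzmann operator for granular gas dynamics with applications}, J. Stat. Phys. 129 (2007).
\bibitem{BCS} N. Ben Abdallah, H. Chaker, C. Schmeiser, \emph{The high field asymptotics for a fermionic Boltzmann equation: entropy solutions and kinetic shock profiles}, J. Hyperbolic Differ. Equ. 4 (2007).
\bibitem{BCaL} M. Bisi, J. A. Ca\~nizo, B. Lods, \emph{Uniqueness in the weakly inelastic regime of the equilibrium state of the inelastic Boltzmann equation driven by a particle bath}, arXiv:1106.2698.
\bibitem{BCL} M. Bisi, J. A. Carrillo, B. Lods, \emph{Equilibrium solution to the inelastic Boltzmann equation driven by a particles thermal bath}, arXiv:0805.3283.
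\bibitem{BS} M. Bisi, G. Spiga, \emph{Fluid-dynamic equations for granular particles in a host medium}, J. Math. Phys. 46 (2005), 113301.
\bibitem{BP} F. Bouchut, B. Perthame, \emph{Kru\v zkov's estimates for scalar conservation laws revisited}, Trans. Amer. Math. Soc. 350 (1998).
\bibitem{CL} J. A. Ca\~nizo, B. Lods, \emph{Exponential trend to equilibrium for the inelastic Boltzmann equation driven by a particle bath}, arXiv:1507.00440.
\bibitem{CKK} M. Choe, M.-J. Kang, C. Kim, \emph{Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks}, arXiv:2605.24392.
\bibitem{DMS} J. Dolbeault, C. Mouhot, C. Schmeiser, \emph{Hypocoercivity for linear kinetic equations conserving mass}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{EP} J. Evans, A. Pilakoutas, \emph{Hypocoercivity for a thermostatted Boltzmann equation}, arXiv:2611.07999.
\bibitem{FG} J. Fr\"ohlich, Z. Gang, \emph{Exponential convergence to the Maxwell distribution for some class of Boltzmann equations}, Comm. Math. Phys. 314 (2012).
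\bibitem{GD} \emph{Gas dynamics from the Boltzmann equation}, preprint, arXiv:2612.37304.
\bibitem{GG} R. G\'omez Gonz\'alez, V. Garz\'o, \emph{Kinetic theory of granular particles immersed in a molecular gas}, J. Fluid Mech. 943 (2022), A9.
\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang, T. Yang, \emph{The limit of the Boltzmann equation to the Euler equations for Riemann problems}, SIAM J. Math. Anal. 45 (2013).
\bibitem{JMS} D. Jacobs, W. McKinney, M. Shearer, \emph{Travelling wave solutions of the modified Korteweg--de Vries--Burgers equation}, J. Differential Equations 116 (1995).
\bibitem{Kr} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Mat. Sb. 81 (1970).
\bibitem{Ku} N. N. Kuznetsov, \emph{Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation}, USSR Comput. Math. Math. Phys. 16 (1976).
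\bibitem{Ky} G. J. Kynch, \emph{A theory of sedimentation}, Trans. Faraday Soc. 48 (1952).
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.
\bibitem{LMT} B. Lods, C. Mouhot, G. Toscani, \emph{Relaxation rate, diffusion approximation and Fick's law for inelastic scattering Boltzmann models}, Kinet. Relat. Models 1 (2008).
\bibitem{LT} B. Lods, G. Toscani, \emph{The dissipative linear Boltzmann equation for hard spheres}, J. Stat. Phys. 117 (2004).
\bibitem{MK} H. P. McKean, \emph{Speed of approach to equilibrium for Kac's caricature of a Maxwellian gas}, Arch. Rational Mech. Anal. 21 (1966).
\bibitem{Na} R. Natalini, \emph{Convergence to equilibrium for the relaxation approximations of conservation laws}, Comm. Pure Appl. Math. 49 (1996).
\bibitem{PT} B. Perthame, E. Tadmor, \emph{A kinetic equation with kinetic entropy functions for scalar conservation laws}, Comm. Math. Phys. 136 (1991).
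\bibitem{Sa} R. Sanabria, \emph{Inelastic Boltzmann equation driven by a particle thermal bath}, arXiv:2002.02811.
\bibitem{Yu} S.-H. Yu, \emph{Hydrodynamic limits with shock waves of the Boltzmann equation}, Comm. Pure Appl. Math. 58 (2005).
\end{thebibliography}
\end{document}
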